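\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Sum}{\sideset{}{^*}\sum}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
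\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Renormalized Stability of Matter]{Renormalized Stability of Matter in the\\ Standard Model of Non-Relativistic QED}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ electrons with spin in the standard model of non-relativistic QED, with a smooth ultraviolet cutoff and no infrared cutoff. We prove that the Hamiltonian satisfies a Lieb--Thirring inequality after the exact self-energy of each electron has been subtracted. The fine structure constant $\alpha$ must be small, but the threshold does not depend on $N$. It follows that free electrons do not bind, even without Coulomb repulsion, which answers a question of Lieb and Loss at small coupling. It also follows that the binding energy of matter is at most a universal constant times $Z^2\alpha^2mc^2$ per particle, and that the volume per electron is bounded below on the scale of the Bohr radius.
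\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with an arbitrary number $N$ of non-relativistic electrons interacting with the quantized radiation field and with fixed nuclei. The system is governed by the Pauli--Fierz Hamiltonian. Its ultraviolet cutoff is kept fixed and should be thought of as comparable to the rest energy $mc^2$. Two different energy scales then occur. A free electron has a self-energy $E(1)$ of order $\alpha mc^2$, which depends on the cutoff and cannot be observed. The binding energy of an atom is much smaller, of order $\alpha^2mc^2$. Stability of matter ought to be a statement about binding energies, that is, about what remains once $NE(1)$ has been subtracted.

When the field is restricted to coherent states, the subtraction causes no difficulty. In the work of Breteaux, Faupin and Payet \cite{BFP}, the energy of an electron reduces in this way to an explicit constant plus the energy of a Pauli electron in a classical magnetic field. The classical problem goes back to \cite{FLL}. Its stability for many particles was proved by Fefferman \cite{Fe} and by Lieb, Loss and Solovej \cite{LLS}, extending the theorems of Dyson and Lenard \cite{DL} and of Lieb and Thirring \cite{LT}. Coherent states, however, do not even give the correct coefficient of $\alpha$ in $E(1)$.

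For the quantized field, Bugliaro, Fr\"ohlich and Graf \cite{BFG} and Fefferman, Fr\"ohlich and Graf \cite{FFG} bounded the total energy from below by a negative multiple of the number of particles. Lieb and Loss \cite{LL} showed that the ground state energy $E(N)$ of $N$ free electrons is at least a positive constant times $N$, whereas charged bosons bind through the radiation field. They pointed out that $E(N)$ should be \emph{exactly} $NE(1)$ in a correct theory. They left this open, together with the stability question for energy differences; see \cite[Sections 1 and 3]{LL}.

To our knowledge, the best bound on the binding energy per electron valid for all $N$ has remained of the order of the self-energy. Sharper results concern a fixed number of electrons. We refer to \cite{GLL,LL2,HS} for binding energies, to \cite{BCFS,Ch,FP} for the effective mass, and to \cite{BH,Fu1,Fu2} for one spinless electron at large cutoff. For Fr\"ohlich polarons, absence of binding for all $N$ was proved in \cite{FLST} with the help of a strong Coulomb repulsion.

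Here we settle both questions of Lieb and Loss for small $\alpha$, uniformly in $N$. The main difficulty is that $E(1)$ has to be recovered exactly. At low density the available kinetic energy per electron is arbitrarily small, so no expansion to finite order in $\alpha$ is accurate enough. Moreover, the photons are massless, and all the electrons draw on the same field energy.

\medskip
\noindent\emph{Notations.}
The letters $c$ and $C$ denote positive universal constants whose values may change. Any other dependence is shown by a subscript. We write $p=-i\nabla_x$ and $\la x\ra=(1+x^2)^{1/2}$. A cube $Q$ has center $z_Q$ and side $\ell_Q$, and $tQ$ is the concentric cube of side $t\ell_Q$. Sums $\sum_q$ run over the unit cubes $z+[0,1)^3$, $z\in\mathbb{Z}^3$. If $\psi$ takes values in a Hilbert space, $|\psi(x)|$ is the norm in that space. Inequalities between operators are meant for their quadratic forms. The facts that we need about the Fock space $\F(\cdot)$ and the fields $\Phi(f)=a(f)+a^*(f)$ are collected in Appendix~\ref{app}.

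\subsection{The Pauli--Fierz Hamiltonian}

We use units in which $\hbar$, $2m$ and the speed of light equal $1$. Let $\fk=L^2(\R^3;\C^3)$, with variable $y$ and momentum $k=-i\nabla_y$. The one-photon space $\fh\subset\fk$ consists of the divergence-free fields. The vector potential has components $A_\mu(x)=\Phi(g_{x,\mu})$, where
\[
\hat g_{x,\mu}(k)=\frac{\sqrt\alpha}{2\pi}\,\frac{\chi(k)}{|k|^{1/2}}\,e^{-ik\cdot x}\Big(e_\mu-\frac{k_\mu k}{|k|^2}\Big).
\]
The index $\mu$ will usually be omitted. The following assumption is made throughout.

\begin{hypothesis}[Conditions on $\chi$]\label{hyp}
The cutoff $\chi$ is a real, radial Schwartz function.
\end{hypothesis}

Put $B=\nabla\wedge A$, $\Pi=p-A(x)$ and $T=(\sigma\cdot\Pi)^2=\Pi^2-\sigma\cdot B(x)$. The Hamiltonian of $N$ free electrons is
\[
\HH_N=\sum_{j=1}^NT_j+\dG(|k|)\qquad\text{on}\quad\bigwedge^NL^2(\R^3;\C^2)\otimes\F(\fh),
\]
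understood as a quadratic form on the form domain of $\sum_jp_j^2+\dG(|k|)$. Its infimum over unit vectors is denoted by $E(N)$. The vacuum, used as a trial state, gives $0\le E(1)\le C_\chi\alpha$.

In the presence of $M$ nuclei with charges $Z_i$ and distinct positions $R_i$, the Hamiltonian is $\HH_N+\alpha V_{\mathrm C}$, where
\[
V_{\mathrm C}=\sum_{j<j'}\frac1{|x_j-x_{j'}|}-\sum_{j,i}\frac{Z_i}{|x_j-R_i|}+\sum_{i<i'}\frac{Z_iZ_{i'}}{|R_i-R_{i'}|}.
\]

\subsection{Main results}

Our main result says that dressed electrons obey a Lieb--Thirring inequality.

\begin{theorem}[Renormalized Lieb--Thirring inequality]\label{thm:LT}
There is a universal constant $C$ with the following property. If $\chi$ satisfies Hypothesis~\ref{hyp}, there are $\alpha_\chi>0$ and $C_\chi$ such that, for all $0<\alpha\le\alpha_\chi$, all $N\ge1$ and all $0\le V\in L^{5/2}(\R^3)$,
\begin{equation}\label{eq:LT}
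\HH_N-NE(1)\ \ge\ \sum_{j=1}^NV(x_j)-C\int V^{5/2}-C_\chi\alpha^3\sum_q\Big(\int_qV\Big)^4 .
\end{equation}
\end{theorem}

\begin{corollary}[Absence of binding]\label{cor}
If $0<\alpha\le\alpha_\chi$, then $E(N)=NE(1)$ for every $N$.
\end{corollary}

\begin{theorem}[Renormalized stability of matter]\label{thm:SM}
There is a universal constant $C$ such that, after decreasing $\alpha_\chi$ if necessary, the following holds for $0<\alpha\le\alpha_\chi$ and $1\le Z\le\alpha^{-2}$. For all $N$ and $M$, all positions of the nuclei and all charges $Z_i\in[0,Z]$,
\begin{equation}\label{eq:SM}
\HH_N+\alpha V_{\mathrm C}\ \ge\ NE(1)-CZ^2\alpha^2(N+M).
\end{equation}
Suppose in addition that $M\le N$ and that $\Psi$ is a normalized state of energy at most $NE(1)$. Then every set $\Omega\subset\R^3$ with $\la\Psi,\sum_j\one_\Omega(x_j)\Psi\ra\ge N/2$ has volume $|\Omega|\ge c_\chi N(Z\alpha)^{-3}$.
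\end{theorem}

\begin{remark}
The order $Z^2\alpha^2$ in \eqref{eq:SM} is optimal, since for $N=M=1$ the ground state energy is at most $E(1)-Z_1^2\alpha^2/4$; see \cite{GLL}.
\end{remark}

\begin{remark}
The last term of \eqref{eq:LT} is at most $C_\chi\alpha^3\int V^4$, and a term of this form is already present for classical fields \cite{LLS}. If $V\le1$, it can be absorbed in $C\int V^{5/2}$.
\end{remark}

\begin{remark}
The results also hold without the term $\sigma\cdot B$. It suffices to read $\Pi$ for $\sigma\cdot\Pi$ in the proofs.
\end{remark}

\begin{remark}
The constant in \eqref{eq:SM} does not depend on the cutoff, but $\alpha_\chi$ does, and we give no numerical value for it. We do not treat sharp cutoffs, nor the ultraviolet limit at fixed $\alpha$.
\end{remark}

To prove Theorem~\ref{thm:LT}, we give each electron the field energy contained in a ball around it, whose radius $\ell$ is a fraction of the distance to the nearest other electron. We show that this share of the energy already produces the full self-energy, up to an error $\eps\ell^{-2}$ with $\eps$ small. To see this, we embed the photon space into a larger one. There the local problem becomes a translation invariant model with photons of mass of order $1/\ell$, perturbed by a slowly varying classical field. A uniform bound on the effective mass of that model then yields a Poincar\'e inequality at scale $\ell$. By the Pauli principle, these Poincar\'e terms dominate the sum of the errors.

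Several ingredients are borrowed from earlier work. Positive local densities for the field energy were used in \cite{BFG,LL}, and localization by isometries of Fock space is due to \cite{DG}. Dividing the field according to nearest neighbor distances is an idea of \cite{FLST}. The local use of the Pauli principle comes from \cite{DL}, and the splitting of the electrons into two groups from \cite{Le,LY}. The pull-through formula goes back to \cite{Fr}. Bounds on the effective mass that are uniform in an infrared regularization were proved in \cite{BCFS,Ch,FP}. We need a modified photon dispersion and give a direct proof.

\subsection{Organisation of the paper}
Section~\ref{sec:prelim} contains estimates for the electron alone, for the photons alone, and for one dressed electron. The main results are proved in Section~\ref{sec:proofs}. The local lower bound is obtained in Section~\ref{sec:local} and summed over the electrons in Section~\ref{sec:sum}. The error is controlled in Section~\ref{sec:pauli}. Theorem~\ref{thm:LT} and Corollary~\ref{cor} are deduced in Section~\ref{sec:LT}, and Theorem~\ref{thm:SM} in Section~\ref{sec:SM}.

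\section{Preliminaries}\label{sec:prelim}

\subsection{Inequalities for the electronic part}

Let $\ell_0\ge1$ be a power of $2$, to be chosen later. No constant in Section~\ref{sec:prelim} depends on it. A \emph{scale function} is a map $r:\R^3\to[\ell_0,\infty)$ with Lipschitz constant at most $1/100$. Let $\cW(r)$ be the family of maximal dyadic cubes satisfying $\ell_Q\le\inf_Qr$. These cubes tile $\R^3$ and have $\ell_Q\ge\ell_0$. If $r\le r'$, then $\cW(r)$ refines $\cW(r')$. By maximality,
\begin{equation}\label{eq:whitney}
\tfrac45\ell_Q\le r\le3\ell_Q\quad\text{on }20Q,\qquad Q\in\cW(r).
\end{equation}
Hence the sides of $Q,Q'\in\cW(r)$ differ at most by a factor $2$ whenever $2Q$ meets $2Q'$.

For $Q\in\cW(r)$ put
\[
\eta^0_Q(x)=\one_{2Q}(x)\prod_{\mu=1}^3\cos^2\frac{\pi(x-z_Q)_\mu}{2\ell_Q},\qquad
\eta_Q=\frac{\eta_Q^0}{\big(\sum_{Q'}(\eta^0_{Q'})^2\big)^{1/2}},\qquad U_Q=\frac{\Delta\eta_Q}{\eta_Q}.
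\]
Then $\sum_Q\eta_Q^2=1$ and $\eta_Q\ge c$ on $\frac32Q$. Up to translations and dilations, only finitely many functions $\eta_Q$ occur. Since $(\cos^2)''/\cos^2=2\tan^2-2$, we have $-C\ell_Q^{-2}\le U_Q\le C\operatorname{dist}(\cdot,\partial(2Q))^{-2}$ in $2Q$. Define the kinetic energy density
\[
\cT[\psi](x)=|\Pi\psi(x)|^2-\la\psi(x),\sigma\cdot B(x)\psi(x)\ra .
\]
An integration by parts gives
\begin{equation}\label{eq:weight}
\int\eta_Q^2|\Pi\psi|^2=\la\eta_Q\psi,(\Pi^2+U_Q)\eta_Q\psi\ra,\qquad
\int\eta_Q^2\cT[\psi]=\la\eta_Q\psi,(T+U_Q)\eta_Q\psi\ra .
\end{equation}
Finally, for $\psi$ with values in a Hilbert space $\mathcal K$, we set
\[
\Var_Q(\psi)=\ell_Q^{-2}\inf_{\phi\in\mathcal K}\int_{\frac32Q}|\psi(x)-\phi|^2\,dx .
\]

\begin{lemma}[Truncated Poincar\'e inequality]\label{lem:poincare}
There is a universal $c>0$ with the following property. For every $\eps>0$ there is $m=m_\eps\ge1$ such that, for all scale functions $r$, all $Q\in\cW(r)$ and all $\psi\in L^2(\R^3;\mathcal K)$,
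\[
\big\la\eta_Q\psi,\big(\min(p^2,m\ell_Q^{-2})+U_Q\big)\eta_Q\psi\big\ra\ge c\Var_Q(\psi)-\eps\ell_Q^{-2}\|\eta_Q\psi\|^2 .
\]
\end{lemma}

\begin{proof}
It suffices to treat one function $\eta=\eta_Q$, with $\ell_Q=1$ and $\mathcal K=\C$. By integration by parts, density and Hardy's inequality,
\[
\la\varphi,(p^2+U_Q)\varphi\ra=\int\eta^2|\nabla(\varphi/\eta)|^2,\qquad\varphi\in H^1_0(2Q).
\]
This form has compact resolvent and kernel $\C\eta$. It is therefore at least $c\|\varphi^\perp\|^2$, where $\varphi^\perp$ is the component of $\varphi$ orthogonal to $\eta$.

We claim that, for large $m$,
\[
\la\varphi,(\min(p^2,m)+U_Q)\varphi\ra\ge c\|\varphi^\perp\|^2-\eps\|\varphi\|^2,\qquad\varphi\in L^2(2Q).
\]
Otherwise there are normalized counterexamples $\varphi_m$ with $m\to\infty$. As $U_Q$ is bounded below, $\la\varphi_m,\min(p^2,m)\varphi_m\ra$ is bounded. Thus the sequence is tight in both position and momentum, and a subsequence converges in $L^2$. By Fatou's lemma, the limit lies in $H^1_0(2Q)$ and violates the bound of the previous paragraph. This proves the claim. Now take $\varphi=\eta\psi$ and use that $\eta\ge c$ on $\frac32Q$.
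\end{proof}

\begin{lemma}[Hardy inequality]\label{lem:hardy}
Let $D$ be a dyadic cube that is a union of cubes of $\cW(r)$, and let $y\in\R^3$. Then
\[
\int_D\min\big(r(x)^{-2},\,\ell_D^{-2}+|x-y|^{-2}\big)|\psi(x)|^2dx\le C\sum_{Q\in\cW(r),\,Q\subset D}\Var_Q(\psi)+C\ell_D^{-5}\Big|\int_D\psi\Big|^2 .
\]
\end{lemma}

\begin{proof}
Let $\phi_Q$ be the mean of $\psi$ over $\frac32Q$. Take a partition of unity $(\vartheta_Q)_{Q\subset D}$ on $D$, with $\vartheta_Q$ supported in $\frac32Q$ and $|\nabla\vartheta_Q|\le C/\ell_Q$, and put $\phi=\sum_Q\vartheta_Q\phi_Q$. On $D$ we have $\phi-\psi=\sum_Q\vartheta_Q(\phi_Q-\psi)$ and $\nabla\phi=\sum_Q\nabla\vartheta_Q\,(\phi_Q-\psi)$. Hence
\[
\int_D\big(|\nabla\phi|^2+(r^{-2}+\ell_D^{-2})|\psi-\phi|^2\big)\le C\sum_{Q\subset D}\Var_Q(\psi).
\]
It remains to apply the Hardy and Poincar\'e inequalities on a cube, which bound $\int_D(\ell_D^{-2}+|x-y|^{-2})|\phi|^2$ by $C\int_D|\nabla\phi|^2+C\ell_D^{-5}|\int_D\phi|^2$.
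\end{proof}

The next bound is well known (see \cite{Er}). We include its short proof.

\begin{lemma}\label{lem:pauliLT}
Let $T$ be the Pauli operator on a cube, with Dirichlet conditions and a smooth classical vector potential satisfying $|B|\le b$. If $0\le\gamma\le1$ is trace class, $W\ge0$ and $\tau>0$, then
\[
\Tr W\gamma\le\tau\Tr T\gamma+C\tau^{-3/2}\int W^{5/2}+Cb^{3/2}\int W .
\]
\end{lemma}

\begin{proof}
We may assume that $b>0$. Let $P=\one(T\le b)$, so that $W\le2PWP+2P^\perp WP^\perp$. Since $P\le e^{1-T/b}$, the diamagnetic inequality bounds the density of $P$ by $Cb^{3/2}$. This controls the first term. For the second, note that $P^\perp\Pi^2P^\perp\le2T$, and apply to $P^\perp\gamma P^\perp$ the magnetic Lieb--Thirring inequality $\Tr(\Pi^2-W')_-\le C\int W'^{5/2}$ \cite[Chapter 4]{LS}, with $W'=4W/\tau$.
\end{proof}

\subsection{Functional inequalities in the one-photon space}\label{sec:photon}

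For $f\in\fh$ put $u_f=\nabla|k|^{-1/2}f$. Then $\la f,|k|f\ra=\int|u_f|^2$, and we regard $|u_f|^2$ as the energy density of the photon. We also have
\begin{equation}\label{eq:gf}
\la g_x,f\ra=\sqrt{2\pi\alpha}\,\big(\chi(k)|k|^{-1/2}f\big)(x),\qquad \nabla_x\la g_x,f\ra=\sqrt{2\pi\alpha}\,\big(\chi(k)u_f\big)(x).
\end{equation}

Fix a radial multiplier $\phi(k)\ge0$ whose convolution kernel is smooth and supported in the unit ball. Normalize it so that
\[
\theta_0(k)=|k|^{3/2}\int_0^1t^{1/2}\phi(tk)\,dt
\]
increases from $0$ to $1$ as $|k|$ goes from $0$ to $\infty$. Then $1-\theta_0=\phi_1+|k|^{3/2}\phi_2$ with Schwartz functions $\phi_1,\phi_2$ and $\phi_1(0)=1$. Fix also smooth functions $\zeta_0,\tilde\zeta_0\ge0$ with $\zeta_0^2+\tilde\zeta_0^2=1$, such that $\zeta_0=1$ for $|y|\le4$ and $\zeta_0=0$ for $|y|\ge5$.

Let $L\ge2$ be a constant. For a dyadic cube $Q$ with center $z$ and side $\ell\ge1$, put $B_Q=B(z,6\ell)$ and
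\[
\zeta=\zeta_0\Big(\frac{y-z}\ell\Big),\qquad\theta=\theta_0\Big(\frac{\ell k}L\Big),\qquad J=\zeta\theta,\qquad\omega_\ell(k)=\frac1\ell\,\frac{\la\ell k\ra^3}{\la\ell k\ra^2+L}.
\]
With $c_1=1/(2+2L)$, we have
\begin{equation}\label{eq:omega}
c_1(|k|+\ell^{-1})\le\omega_\ell(k)\le\la k\ra,\qquad|k|\le\omega_\ell(k)+\frac L{\ell^2|k|}.
\end{equation}
The share of the field energy assigned to $Q$ is the form $\fe_Q[f]=\la Jf,\omega_\ell Jf\ra$ on $\fh$.

\begin{lemma}\label{lem:share}
For a suitable universal $L$, which is fixed from now on,
\[
\fe_Q[f]\le\|\one_{B_Q}u_f\|^2-\tfrac12\|\la\ell k\ra^{-1}\one_{B_Q}u_f\|^2 .
\]
\end{lemma}

\begin{proof}
By construction, $\theta|k|^{-3/2}$ is the convolution with a function $n$ that is supported in $|y|\le\ell/L$ and satisfies $\|n\|_1\le C\ell^{3/2}$. Thus
\begin{equation}\label{eq:n}
\theta f=-\operatorname{div}(n*u_f),
\end{equation}
and $Jf=-\zeta\operatorname{div}(n*\one_{B_Q}u_f)$.

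By scaling we may take $\ell=1$. The symbol $\omega=\omega_1$ satisfies $|\partial^\beta\omega|\le C_\beta\la k\ra^{1-|\beta|}$ uniformly in $L$. By pseudodifferential calculus, its double commutators with $\zeta_0$ and with $\tilde\zeta_0$ are of order $-1$. The IMS formula therefore gives $\zeta\omega\zeta\le\omega+C_0\la k\ra^{-1}$, with $C_0$ independent of $L$. It remains to check that
\[
\theta_0(k/L)^2\big(\omega(k)+C_0\la k\ra^{-1}\big)\le|k|\big(1-\tfrac12\la k\ra^{-2}\big).
\]
If $\la k\ra^2\ge L$, then $\omega\le|k|+(1-L/2)\la k\ra^{-1}$, and the inequality holds once $L\ge2C_0+4$. If $\la k\ra^2\le L$, then $\theta_0(k/L)^2\le C|k|L^{-2}$, and the left side is at most $|k|/2$ for large $L$.
\end{proof}

The last term in Lemma~\ref{lem:share} is energy that the electron does not use. It will control the slowly varying part of the field, which we measure as follows. Let $\varrho=\ell+|y-z|$ and $w_Q=\ell^{1/2}\varrho^{-7/2}$, so that $\int w_Q\le C$. Define
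\[
\fs_Q[f]=\sup\Big\{|\la\varphi,u_f\ra|^2:\int\frac{|\varphi|^2+\varrho^2|\nabla\varphi|^2}{w_Q}\le1\Big\},\qquad\cR_Q=\ell^{-2}+\ell^2\dG(\fs_Q).
\]
Being the square of a dual Hilbert norm, $\fs_Q$ is a quadratic form. Clearly,
\begin{equation}\label{eq:test}
|\varphi|+\varrho|\nabla\varphi|\le w_Q\quad\Longrightarrow\quad|\la\varphi,u_f\ra|^2\le C\fs_Q[f].
\end{equation}
For a scale function $r$, let $\mathcal D(r)$ be the set of all dyadic cubes with $\ell_Q\ge\max(\ell_0,r(z_Q)/4)$.

\begin{lemma}[Sharing the field energy]\label{lem:loc}
Let $Q_1,\dots,Q_n$ be dyadic cubes of side at least $1$. Suppose that the balls $B_{Q_i}$ are disjoint and that $\ell_{Q_i}\le2r$ on $B_{Q_i}$. Then, on $\fh$,
\[
|k|\ \ge\ \sum_i\fe_{Q_i}+c\sum_{Q\in\mathcal D(r)}\ell_Q^{5/2}\fs_Q .
\]
\end{lemma}

\begin{proof}
Define a function $G$ as follows. Outside the balls it equals $|u_f|$. On $B_{Q_i}$ it is constant, with $\int_{B_{Q_i}}G^2=\|\la\ell_{Q_i}k\ra^{-1}\one_{B_{Q_i}}u_f\|^2$. By Lemma~\ref{lem:share}, $\la f,|k|f\ra-\sum_i\fe_{Q_i}[f]\ge\frac12\int G^2$.

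Let $Q\in\mathcal D(r)$. On $B_{Q_i}$ we have $\ell_{Q_i}\le2r\le8\varrho$, so $w_Q$ varies there by a bounded factor. Extending $\varphi$ from $B_{Q_i}$ to $\R^3$ in $H^1$, we get
\[
|\la\varphi,\one_{B_{Q_i}}u_f\ra|^2\le C\int_{B_{Q_i}}\big(|\varphi|^2+\varrho^2|\nabla\varphi|^2\big)\int_{B_{Q_i}}G^2 .
\]
The Cauchy--Schwarz inequality now gives $\fs_Q[f]\le C\int w_QG^2$. The sum of $w_Q$ over the dyadic cubes of side $\ell$ is at most $C\ell^{-3}$. Hence $\sum_{\ell_Q\ge1}\ell_Q^{5/2}w_Q\le C$, and the lemma follows.
\end{proof}

We next complete $J$ to an isometry. Put $\tilde\zeta=(1-\zeta^2)^{1/2}$ and $\tilde\theta=(1-\theta^2)^{1/2}$, and define $\cI:\fh\to\fk\oplus\fk^2$ and $s_x\in\fk^2$ by
\[
\cI f=Jf\oplus(\tilde\zeta\theta f,\tilde\theta f),\qquad s_x=\Big(\frac{\tilde\zeta}{1+\zeta}\,g_x,\ \frac{\tilde\theta}{1+\theta}\,g_x\Big).
\]
The functions $g_x$ and $s_x$ are real, and $\cI$ preserves reality. For $f\in\fh$,
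\begin{equation}\label{eq:sx}
\la0\oplus s_x,\cI f\ra=\la(1-\zeta)g_x,\theta f\ra+\la g_x,(1-\theta)f\ra=\la g_x,f-Jf\ra .
\end{equation}
In other words, $\cI^*(g_x\oplus s_x)=g_x$. The operator
\[
A_Q=\Phi(g_Q),\qquad g_Q=\cI^*(0\oplus s_z),
\]
will play the role of the mean value of $A$ on $Q$.

\begin{lemma}\label{lem:soft}
Let $\hat Q$ be the dyadic parent of $Q$.
\begin{enumerate}
\item[(i)] For $x\in3Q$ and $|\beta|\le3$ we have $\|\partial_x^\beta s_x\|^2\le C_\chi\alpha\ell^{-2-2|\beta|}$. If moreover $\beta\neq0$, then $|\la0\oplus\partial_x^\beta s_x,\cI f\ra|^2\le C_\chi\alpha\ell^{2-2|\beta|}\fs_Q[f]$.
\item[(ii)] $|A_Q-A_{\hat Q}|^2\le C_\chi\alpha\cR_Q$.
\item[(iii)] The quantity $b_Q=\sup_{3Q}(|B|+|A-A_Q|)$ satisfies $b_Q^2\le C_{\chi,\ell}\,\alpha\cR_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a standard fact. Suppose that a multiplier is a Schwartz function times a function that is homogeneous of degree $d>-3$ and smooth away from $0$. Then the derivatives of order $i$ of its kernel are $O(\la y\ra^{-3-d-i})$. In particular, $|\partial^\beta g_x(y)|\le C_{\chi,\beta}\sqrt\alpha\la x-y\ra^{-5/2-|\beta|}$. Since $\tilde\zeta$ vanishes within distance $\ell$ of $3Q$ and $\tilde\theta$ decays rapidly in $\ell k$, the first part of (i) follows.

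By \eqref{eq:n}, the first term in the middle of \eqref{eq:sx} equals $\la\varphi_x,u_f\ra$ with $\varphi_x=n*\nabla((1-\zeta)g_x)$. For $x\in3Q$ and $0\le|\beta|\le3$,
\begin{equation}\label{eq:phix}
|\partial_x^\beta\varphi_x|+\varrho|\nabla\partial_x^\beta\varphi_x|\le C_\chi\sqrt\alpha\,\ell^{3/2}\varrho^{-7/2-|\beta|}\le C_\chi\sqrt\alpha\,\ell^{1-|\beta|}w_Q .
\end{equation}
By \eqref{eq:gf}, the gradient in $x$ of the second term is $\sqrt{2\pi\alpha}\,(\chi(1-\theta)u_f)(x)$. In view of the form of $1-\theta_0$, the derivatives of order $i$ of the kernel of $\chi(1-\theta)$ are bounded by $C_{\chi,i}\ell^{3/2}(\ell+|y|)^{-9/2-i}$. Together with \eqref{eq:test}, this proves (i).

For (ii), we first note that $\|g_Q\|+\|g_{\hat Q}\|\le C_\chi\sqrt\alpha/\ell$ by (i). In $\la g_Q-g_{\hat Q},f\ra$, the two contributions of the first type are covered by \eqref{eq:phix}. Those of the second type combine to $\sqrt\alpha\,(\phi_3(\ell k)|k|^{-1/2}f)(z)$, where $\phi_3$ has the same form as $1-\theta_0$ but vanishes at the origin. Thus $\phi_3=k\cdot(\phi_4+|k|^{-1/2}k\,\phi_5)$, with $\phi_4,\phi_5$ in a bounded set of Schwartz functions. This contribution is therefore $\la\varphi,u_f\ra$ with $|\varphi|+\varrho|\nabla\varphi|\le C_\chi\sqrt\alpha\,\ell w_Q$. Hence $|\la g_Q-g_{\hat Q},f\ra|^2\le C_\chi\alpha\ell^2\fs_Q[f]$, and \eqref{eq:A1} gives (ii).

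In (iii) the constant may depend on $\ell$. By \eqref{eq:gf}, \eqref{eq:test} and \eqref{eq:A1}, we have $|\partial^\beta A(x)|^2\le C_{\chi,\ell}\alpha\cR_Q$ for $x\in3Q$ and $1\le|\beta|\le3$. The same bound holds for $|A(z)-A_Q|^2$, because $\la g_z-g_Q,f\ra=\la n*\nabla(\zeta g_z),u_f\ra$. We conclude with the embedding $H^2(3Q)\subset L^\infty(3Q)$.
\end{proof}

\subsection{Estimates on one dressed electron}

For $\ell\ge1$, consider the translation invariant operator
\[
h=T+\dG(\omega_\ell)\qquad\text{on}\quad L^2(\R^3;\C^2)\otimes\F(\fk).
\]
Let $e_0=\inf\sigma(h)$. Let $\cN$ be the number operator, $P_{\mathrm f}=\dG(k)$, and $\mathsf P=p+P_{\mathrm f}$ the total momentum.

\begin{proposition}\label{prop:one}
If $\alpha$ is small, depending only on $\chi$, then $K=h-e_0$ satisfies the following bounds for all $\ell\ge1$:
\begin{enumerate}
\item[(a)] $K\ge(1-C_\chi\alpha^{2/3})\min(\mathsf P^2,c)$;
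\item[(b)] $\one(\cN\ge1)\le C_\chi\alpha+C\ell K$;
\item[(c)] $V(x)\le C\|V\|_{3/2}K$ for all $V\ge0$;
\item[(d)] $2q\cdot\Pi\le K+q^2$ for all $q\in\R^3$;
\item[(e)] $e_0\ge E(1)-C_\chi\alpha\ell^{-2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\omega=\omega_\ell$. At total momentum $P$, the operator $h$ reduces to
\[
h(P)=\Pi(P)^2-\sigma\cdot B(0)+\dG(\omega),\qquad\Pi(P)=P-P_{\mathrm f}-A(0).
\]
The function $\Sigma(P)=\inf\sigma(h(P))$ is continuous and radial, and $\Sigma(0)\le1$. For small $\alpha$, \eqref{eq:A1} and \eqref{eq:omega} give
\begin{equation}\label{eq:rough}
\Pi(P)^2\le h(P)+1,\qquad h(P)\ge\tfrac12\big((P-P_{\mathrm f})^2+\dG(\omega)\big)-1\ge\tfrac12c_1|P|-2 .
\end{equation}
Let $v\in\R^3$ with $|v|\le c_1/4$. Then $\Sigma(P)-v\cdot P$ attains its minimum $e(v)$, and $\Sigma\le C$ at every minimizer. Put
\[
K(P)=h(P)-v\cdot P-e(v),\qquad K'(P)=2\Pi(P)-v .
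\]
For all $q$ we have $0\le K(P+q)=K(P)+q\cdot K'(P)+q^2$. Taking $v=0$ proves (d). In general it follows that $K(P+q)\le2K(P)+2q^2$ and that, for $s>0$ and unit vectors $\nu$,
\begin{equation}\label{eq:sumrule}
\big\|(K(P)+s)^{-1/2}\,\nu\cdot K'(P)\,(K(P)+s)^{-1/2}\big\|\le s^{-1/2}.
\end{equation}
In Steps 1 to 4 we write $K=K(P)$, $K'=K'(P)$ and $K_k=K(P-k)$. The letter $G$ stands for $\sqrt\alpha|k|^{-1/2}$ times a bounded, rapidly decreasing function of $k$, which depends only on $\chi$ and may change from line to line.

\smallskip
\emph{Step 1: the low energy subspace.} Let $\hat g=\hat g_0$ and
\[
\omega_v=\omega-v\cdot k\ge\tfrac34\omega,\qquad f_v=\frac{v\cdot\hat g}{\omega_v},\qquad\tilde a(k)=a(k)-f_v(k).
\]
Since $f_v\in L^2$, the operator $\tilde\cN=\int\tilde a^*\tilde a\,dk$ is unitarily equivalent to $\cN$. Because of the spin, its kernel has dimension $2$. The commutation relations give the pull-through formula
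\begin{equation}\label{eq:pull}
\tilde a(k)K=(K_k+\omega_v)\tilde a(k)-j(k),\qquad j=j_1\cdot K'+j_0,
\end{equation}
where $j_1=\hat g+kf_v$ and $j_0=-i\sigma\cdot(k\wedge\hat g)-k^2f_v$. Note that $|j_1|\le G$ and $\|j_0\|\le|k|G$. For $s\ge\omega_v$ we have $K+s\le C\la k\ra(K_k+s)$, so \eqref{eq:sumrule} implies
\begin{equation}\label{eq:j}
\|(K_k+s)^{-1/2}j(k)(K+s)^{-1/2}\|\le Gs^{-1/2}.
\end{equation}

Let $\kappa=c_1/(4\ell)\le\omega_v/3$ and $\Theta=\one(K\le\kappa)$. For $\psi\in\operatorname{Ran}\Theta$ we have $\tilde a\psi=(K_k+\omega_v)^{-1}(j\psi+\tilde aK\psi)$, and hence
\[
\|\tilde a(k)\psi\|\le G|k|^{-1/2}\|\psi\|+(3\kappa)^{-1}\|\tilde a(k)K\psi\| .
\]
Taking the $L^2$ norm in $k$ gives $\|\tilde\cN^{1/2}\Theta\|\le C_\chi\sqrt\alpha+\frac13\|\tilde\cN^{1/2}\Theta\|$. The left side is finite because $\inf\omega>0$. Therefore
\begin{equation}\label{eq:number}
\|\tilde\cN^{1/2}\Theta\|^2\le C_\chi\alpha\qquad\text{for every }P .
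\end{equation}
For $v=0$ this proves (b), since $1-\Theta\le K/\kappa$. It also shows that $\Theta$ has rank at most $2$.

\smallskip
\emph{Step 2: curvature at a minimizer.} Let $P$ minimize $\Sigma(P)-v\cdot P$. Then $0$ is an isolated eigenvalue of $K$. Complex conjugation in momentum space, followed by $\sigma_2$, commutes with every $h(P')$ and has square $-1$. All finite multiplicities are therefore even (Kramers degeneracy, see \cite{LMS}). Thus $\operatorname{Ran}\Theta=\ker K$ has dimension $2$, the eigenvalue does not split near $P$, and $\Sigma$ is analytic near $P$. Perturbation theory gives $\nabla\Sigma(P)=v$, $\Theta K'\Theta=0$ and
\begin{equation}\label{eq:hess}
\partial_\nu^2\Sigma(P)=2-2\int_0^\infty\|\xi_s\|^2ds,\qquad\xi_s=(K+s)^{-1}\nu\cdot K'\psi,
\end{equation}
for every normalized $\psi\in\ker K$. By \eqref{eq:sumrule} and \eqref{eq:rough},
\begin{equation}\label{eq:xi0}
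\|(K+s)^{1/2}\xi_s\|\le1,\qquad\|\xi_s\|\le C/s .
\end{equation}

The vector $\xi_s$ is orthogonal to $\ker K$. By \eqref{eq:number}, the projections onto the two-dimensional spaces $\ker K$ and $\ker\tilde\cN$ differ by at most $C_\chi\sqrt\alpha$ in norm. Hence $\|\xi_s\|^2\le2\int\|\tilde a(k)\xi_s\|^2dk$. With $s'=\omega_v+s$, formula \eqref{eq:pull} gives
\[
\tilde a\xi_s=(K_k+s')^{-1}\big(j\xi_s+\nu\cdot K'(P-k)\,\tilde a\psi-2\nu\cdot\hat g\,\psi\big).
\]
By \eqref{eq:j} and \eqref{eq:xi0}, the first term has norm at most $G(s'^{-1}+s'^{-1/2}\|\xi_s\|)$. By \eqref{eq:pull} and \eqref{eq:j}, $\|(K_k+\omega_v)^{1/2}\tilde a\psi\|\le G$, so \eqref{eq:sumrule} bounds the second term by $G(s'\omega_v)^{-1/2}$. The third is at most $G/s'$. Altogether,
\[
\|\tilde a(k)\xi_s\|^2\le G^2\big(|k|^{-1}\|\xi_s\|^2+|k|^{-3/2}s^{-1/2}\big).
\]
We integrate over $k$ and absorb the first term, obtaining
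\begin{equation}\label{eq:xi}
\|\xi_s\|^2\le C_\chi\alpha s^{-1/2}.
\end{equation}
Inserting \eqref{eq:xi0} and \eqref{eq:xi} in \eqref{eq:hess}, we find $\partial_\nu^2\Sigma(P)\ge2(1-\delta)$ with $\delta=C_\chi\alpha^{2/3}$.

\smallskip
\emph{Step 3: proof of} (a). Let $P_v$ be a minimizer as in Step 2. If $P_v\ne0$, choose $\nu\perp P_v$. Since $\Sigma$ is radial, $|\partial_\nu^2\Sigma(P_v)|=|v|/|P_v|$. Hence $|P_v|\le|v|/(2-2\delta)$ in all cases. We also have $e(v)-e(v')\ge-|v-v'||P_v|$. Integrating along a segment gives $e(v)\ge e_0-v^2/(4-4\delta)$. Now use $\Sigma(P)\ge e(v)+v\cdot P$, with $v$ parallel to $P$ and of length $2(1-\delta)\min(|P|,c_1/8)$. This yields (a).

\smallskip
\emph{Step 4: proof of} (e). Take $v=0$, so that the minimizer is $P=0$, and let $\psi$ be as in Step 2. Then $a(k)\psi=(K_k+\omega)^{-1}j\psi$, and
\[
(K_k+\omega)^{-1}\nu\cdot K'\psi=\xi_\omega+(K_k+\omega)^{-1}(k\cdot K'-k^2)\xi_\omega .
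\]
By \eqref{eq:sumrule} and \eqref{eq:xi0}, the last term has norm at most $C\la k\ra^{1/2}$. Using \eqref{eq:xi} we get $\|a(k)\psi\|\le G|k|^{-1/4}$, and therefore $\la\psi,\dG(|k|^{-1})\psi\ra\le C_\chi\alpha$.

Longitudinal photons are not coupled to the electron, so $E(1)$ is unchanged if $\fh$ is replaced by $\fk$. We may thus use $\psi$ as a trial state for $\HH_1$ at zero total momentum. By \eqref{eq:omega},
\[
E(1)\le e_0+\la\psi,\dG(|k|-\omega)\psi\ra\le e_0+C_\chi\alpha\ell^{-2}.
\]

\smallskip
\emph{Step 5: proof of} (c). We return to $K=h-e_0$. Split $\psi=\psi_1+\psi_2$, where $\psi_1=\one(|\mathsf P|\le1)\psi$. Since $\mathsf P=e^{-ix\cdot P_{\mathrm f}}p\,e^{ix\cdot P_{\mathrm f}}$, Sobolev's inequality and (a) give $\|\psi_1\|_6^2\le C\|\mathsf P\psi_1\|^2\le C\la\psi_1,K\psi_1\ra$. The diamagnetic inequality, \eqref{eq:rough} and (a) give $\|\psi_2\|_6^2\le C\|\Pi\psi_2\|^2\le C\la\psi_2,K\psi_2\ra$. H\"older's inequality finishes the proof.
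\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Let $\eps>0$ be small. It will eventually be given a universal value. Throughout this section, $\alpha$ is assumed to be small depending only on $\eps$ and $\chi$.

\subsection{Energy of an isolated electron}\label{sec:local}

In this subsection $\psi$ is a function of one electron position, with values in the tensor product of $\F(\fh)$ and the spin spaces. For $Q\in\cW(r)$ define
\begin{align*}
\cE_Q[\psi]&=\int\eta_Q^2\big(\cT[\psi]-E(1)|\psi|^2\big)+\one(\ell_Q>\ell_0)\,\la\eta_Q\psi,\dG(\fe_Q)\eta_Q\psi\ra,\\
\cP_Q[\psi]&=\Var_Q\big(e^{-iA_Q\cdot x}\psi\big).
\end{align*}

\begin{proposition}[Local lower bound]\label{prop:local}
There are $\delta>0$ and $\ell_0$, depending only on $\eps$, with the following property. If $\ell_Q>\ell_0$, $V\ge0$ and $\|V\|_{L^{3/2}(2Q)}\le\delta$, then
\[
\cE_Q[\psi]\ge c\,\cP_Q[\psi]+\int\eta_Q^2V|\psi|^2-3\eps\la\eta_Q\psi,\cR_Q\eta_Q\psi\ra .
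\]
\end{proposition}

\begin{proof}
Write $\ell=\ell_Q$ and $z=z_Q$, and assume without loss that $V=0$ outside $2Q$. Let $t(p)=\min(p^2,m\ell^{-2})$, with $m$ from Lemma~\ref{lem:poincare}. We choose $\delta$ as a small universal multiple of $\eps/m$, and then $\ell_0$ as a large multiple of $m/\delta$. Since $t(p)\le t(\mathsf P)+m\ell^{-2}\one(\cN\ge1)$, parts (a), (b) and (c) of Proposition~\ref{prop:one} give
\begin{equation}\label{eq:tV}
t(p)+V\le(1+C\delta)K+\delta\ell^{-2}.
\end{equation}

\smallskip
\emph{Step 1: adding a classical field.} Let $F$ be a smooth real vector field and $b=\sup_{3Q}|\nabla F|$. Let $K_F$ be obtained from $K$ by replacing $A$ with $A+F$. We claim that, on functions supported in $2Q$,
\begin{equation}\label{eq:classical}
K_F\ge t(p-F(z))+V-\eps\ell^{-2}-C_\eps\ell^2b^2 .
\end{equation}

Suppose first that $\varphi$ is supported in a convex subset of $2Q$ of diameter at most $d$, and let $z'$ be a point of this subset. After a gauge transformation we may assume that $F(z')=0$. We may also modify $F$ outside the subset so that its components are bounded by $bd$ and have Lipschitz constant at most $b$. Since $K\ge0$, the IMS formula for the partition of unity made of $F_\mu/(2bd)$ and $(1-F_\mu^2/(2bd)^2)^{1/2}$ shows that
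\[
F_\mu(K+d^{-2})F_\mu\le Cb^2d^2(K+d^{-2}).
\]
By Proposition~\ref{prop:one}(d), $\pm2\Pi_\mu\le d\,(K+d^{-2})$. Hence $|\la F_\mu\varphi,\Pi_\mu\varphi\ra|\le Cbd^2\la\varphi,(K+d^{-2})\varphi\ra$. Expanding $K_F$ and undoing the gauge transformation, we obtain
\begin{equation}\label{eq:freeze}
\la\varphi,K_F\varphi\ra\ge(1-Cbd^2)\la\varphi,K_{F(z')}\varphi\ra-Cb\|\varphi\|^2 .
\end{equation}

If $b\ell^2\le\delta$, we use \eqref{eq:freeze} with $d=4\ell$ and $z'=z$. Then \eqref{eq:classical} follows from \eqref{eq:tV}, because $C\delta m\le\eps$ and $C\delta V\le C\delta^2K$.

If $b\ell^2>\delta$, we localize by the IMS formula to sets of diameter $d=(\delta/b)^{1/2}$. On each of them we use \eqref{eq:freeze} and $V\le\frac12K_{F(z')}$. This gives $K_F\ge V-Cb/\delta$. Since now $t\le mb/\delta$ and $b\le\ell^2b^2/\delta$, we obtain \eqref{eq:classical} again.

\smallskip
\emph{Step 2: enlarging the Fock space.} Put $\varphi=\eta_Q\psi$ and $\tilde\varphi=\Gamma(\cI)\varphi$. The latter takes values in $\F(\fk)\otimes\F(\fk^2)$. In the Schr\"odinger representation of the second factor, $F(x)=\Phi(0\oplus s_x)$ is a smooth classical random field. Since $\cI^*(g_x\oplus s_x)=g_x$, normal ordering and \eqref{eq:A2} give
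\begin{equation}\label{eq:embed}
\la\varphi,(T+\dG(\fe_Q))\varphi\ra=\la\tilde\varphi,(K_F+e_0)\tilde\varphi\ra-\int\|s_x\|^2|\varphi(x)|^2dx .
\end{equation}
We apply \eqref{eq:classical} to each realization of $F$. By Lemma~\ref{lem:soft}(i), \eqref{eq:A1} and the embedding $H^2(3Q)\subset L^\infty(3Q)$,
\[
\la\tilde\varphi,\ell^2b^2\tilde\varphi\ra+\int\|s_x\|^2|\varphi(x)|^2dx\le C_\chi\alpha\la\varphi,\cR_Q\varphi\ra .
\]

The operator $\tilde A_Q=\Phi(\cI g_Q)$ commutes with $F(z)$ and with $p$, and $\tilde A_Q\Gamma(\cI)=\Gamma(\cI)A_Q$. The vector $0\oplus s_z-\cI g_Q$ is the component of $0\oplus s_z$ orthogonal to $\operatorname{Ran}\cI$. Hence $\|(F(z)-\tilde A_Q)\tilde\varphi\|\le\|s_z\|\|\varphi\|$. As $t$ has Lipschitz constant $2\sqrt m/\ell$, it follows that
\[
\la\tilde\varphi,t(p-F(z))\tilde\varphi\ra\ge\la\varphi,t(p-A_Q)\varphi\ra-C_{\eps,\chi}\sqrt\alpha\,\ell^{-2}\|\varphi\|^2 .
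\]
We insert these bounds and Proposition~\ref{prop:one}(e) in \eqref{eq:embed}. For small $\alpha$ this gives
\[
\la\varphi,(T+\dG(\fe_Q)-E(1))\varphi\ra\ge\la\varphi,(t(p-A_Q)+V-2\eps\cR_Q)\varphi\ra .
\]
To conclude, add $\la\varphi,U_Q\varphi\ra$, use \eqref{eq:weight}, and apply Lemma~\ref{lem:poincare} to $e^{-iA_Q\cdot x}\psi$.
\end{proof}

\subsection{Summation over the electrons}\label{sec:sum}

From now on $\delta$ and $\ell_0$ are those of Proposition~\ref{prop:local}, and $\alpha$ is so small that $E(1)\le\eps\ell_0^{-2}$. Let $V\ge0$ be bounded with compact support. Let $\Psi$ be a normalized state in the form domain of $\HH_N$, and write $\la\cdot\ra$ for expectations in $\Psi$.

Given $\lambda_0>0$, define the $1$-Lipschitz function
\[
\lambda(y)=\min\Big(\lambda_0+|y|,\ \sup\{t>0:\|V\|_{L^{3/2}(B(y,t))}\le\delta\}\Big).
\]
Where the second entry is the smaller one, $\delta^{3/2}\lambda^{-3}$ is bounded by a constant times the maximal function of $V^{3/2}$. The maximal inequality in $L^{5/3}$ therefore gives
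\begin{equation}\label{eq:lambda}
\int\lambda^{-5}\le C\lambda_0^{-2}+C_\eps\int V^{5/2}.
\end{equation}

For a finite configuration $Y$ of points, let $d_1(y,Y)$ and $d_2(y,Y)$ be the distances from $y$ to the nearest and to the second nearest point of $Y$. They are infinite if there is no such point. We introduce the scale functions
\[
r'_Y=\max\Big(\ell_0,\frac{\min(\lambda,d_1(\cdot,Y))}{100}\Big),\qquad r_Y=\max\Big(\ell_0,\frac{\min(\lambda,d_2(\cdot,Y))}{100}\Big).
\]
Let $X=(x_1,\dots,x_N)$, let $\hat X_j$ be $X$ with $x_j$ removed, and put $r_j=r'_{\hat X_j}$. The function $r_j$ does not depend on $x_j$, and $r_j(x_j)=r_X(x_j)$. We use the abbreviation
\[
\Sum\ =\ \sum_{j=1}^N\int d\hat X_j\sum_{Q\in\cW(r_j)},\qquad\text{with }\psi=\Psi(\cdot,\hat X_j)\text{ in the summand}.
\]
The three quantities to be compared are
\[
\cP=\Sum\cP_Q[\psi],\qqua\cL(X)=\sum_jr_X(x_j)^{-2},\qquad\cS(X)=\sum_{Q\in\mathcal D(r_X)}\ell_Q^{5/2}\dG(\fs_Q).
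\]

\begin{proposition}\label{prop:master}
We have
\begin{multline*}
\Big\la\HH_N-NE(1)-\frac12\sum_jV(x_j)\Big\ra\ge c\big(\cP+\la\cS\ra\big)-C\eps\la\cL+\cS\ra\\
-C_\eps\int V^{5/2}-C_{\eps,\chi}\alpha^3\sum_q\Big(\int_qV\Big)^4 .
\end{multline*}
\end{proposition}

\begin{pro}
\emph{Step 1: the field energy.} Fix $X$, and choose for each $j$ a cube $Q_j\in\cW(r_j)$ with $x_j\in2Q_j$. If $\ell_{Q_j}>\ell_0$, then every other electron is at distance at least $98\ell_{Q_j}$ from $x_j$, while $B_{Q_j}\subset B(x_j,8\ell_{Q_j})$. These balls are therefore disjoint, and $r_X\ge\ell_{Q_j}/2$ on $B_{Q_j}$ by \eqref{eq:whitney}. We apply Lemma~\ref{lem:loc} to them with $r=r_X$, and average over all choices with the weights $\prod_j\eta_{Q_j}(x_j)^2$. This shows that $\la\cS\ra$ is finite and that
\begin{equation}\label{eq:step1}
\la\HH_N-NE(1)\ra\ge\Sum\cE_Q[\psi]+c\la\cS\ra .
\end{equation}

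\smallskip
\emph{Step 2: lower bounds on each cube.} If $\ell_Q>\ell_0$, then $\lambda(z_Q)\ge100\ell_Q$, so Proposition~\ref{prop:local} applies. Moreover, when $x_j\in2Q$, it is the only electron in $2Q$, and $Q\in\mathcal D(r_X)$. The error terms of Proposition~\ref{prop:local} thus add up to at most $C\eps\la\cL+\cS\ra$.

For any cube with $\ell_Q\le4\ell_0$, formula \eqref{eq:weight} gives the crude bound
\begin{equation}\label{eq:crude}
\cE_Q[\psi]\ge\|\sigma\cdot\Pi\,\eta_Q\psi\|^2-C\ell_0^{-2}\|\eta_Q\psi\|^2\ge c\int_Q|\sigma\cdot\Pi\psi|^2-C\ell_0^{-2}\int_{2Q}|\psi|^2 .
\end{equation}

Now let $\ell_Q=\ell_0$. Then $\cE_Q$ contains no field energy, so we may work with a fixed realization of $A$ in the Schr\"odinger representation. Call $Q$ \emph{good} if $b_Q\le\eps\ell_0^{-2}$ and $\|V\|_{L^{3/2}(2Q)}\le\eps$, and \emph{bad} otherwise. On a good cube, the Poincar\'e inequality gives
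\[
\int\eta_Q^2|\Pi\psi|^2\ge c\,\cP_Q[\psi]-\eps\ell_0^{-2}\|\eta_Q\psi\|^2 ,
\]
while the Sobolev and diamagnetic inequalities and \eqref{eq:weight} give
\[
\int\eta_Q^2V|\psi|^2\le C\eps\Big(\int\eta_Q^2|\Pi\psi|^2+\ell_0^{-2}\|\eta_Q\psi\|^2\Big).
\]
On a bad cube we use \eqref{eq:crude} and the trivial bound $\cP_Q[\psi]\le\ell_0^{-2}\int_{2Q}|\psi|^2$. In both cases, with $W_Q=(V+C\ell_0^{-2})\one_{2Q}$,
\begin{equation}\label{eq:minimal}
\cE_Q[\psi]\ge c\,\cP_Q[\psi]+\int\eta_Q^2V|\psi|^2-C\eps\ell_0^{-2}\|\eta_Q\psi\|^2-\la\psi,\one(Q\text{ bad})W_Q\psi\ra .
\end{equation}

For $\ell_Q\le4\ell_0$, we combine \eqref{eq:crude} with weight $\eps$ and Proposition~\ref{prop:local} or \eqref{eq:minimal} with weight $1-\eps$. Summing, we find
\begin{equation}\label{eq:step2}
\Sum\cE_Q[\psi]\ge c\,\cP+\frac12\Big\la\sum_jV(x_j)\Big\ra+c\eps\cT_0-C\eps\la\cL+\cS\ra-\mathcal B,
\end{equation}
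where
\begin{align*}
\cT_0&=\sum_j\int\one\big(r_X(x_j)\le4\ell_0\big)\,|\sigma_j\cdot\Pi_j\Psi|^2\,dX,\\
\mathcal B&=\Sum\one(\ell_Q=\ell_0)\,\la\psi,\one(Q\text{ bad})W_Q\psi\ra .
\end{align*}

\smallskip
\emph{Step 3: the bad cubes.} Fix a dyadic cube $Q$ of side $\ell_0$. Let $X^Q$ be obtained from $X$ by moving all the electrons in $3Q$ to $z_Q$. Let $O_Q$ be the set of configurations that have an electron in $3Q$ and satisfy $r_{X^Q}(z_Q)\le\frac72\ell_0$.

For $y\in3Q$ we have $|r_{X^Q}(z_Q)-r_X(y)|\le\ell_0/10$. By \eqref{eq:whitney}, only configurations in $O_Q$ contribute to the part of $\mathcal B$ coming from $Q$. Conversely, if $X\in O_Q$, then $r_X\le4\ell_0$ on $3Q$, and in particular $Q\in\mathcal D(r_X)$.

Fix the set $I$ of electrons in $3Q$, the positions of the other electrons, and the realization of $A$. These data decide whether $X\in O_Q$ and whether $Q$ is bad. The restriction of $\Psi$ to $(3Q)^I$ is antisymmetric, so after normalization its one-body density matrix satisfies $0\le\gamma\le1$.

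Take a cutoff $0\le\vartheta\le1$ that is supported in $3Q$, equals $1$ on $2Q$, and satisfies $|\nabla\vartheta|\le C/\ell_0$. We apply Lemma~\ref{lem:pauliLT} to $\vartheta\gamma\vartheta$ and $W_Q$. After integration over $O_Q$ and summation over $Q$, the kinetic term contributes at most $C\tau(\cT_0+\la\cL\ra)$. We take for $\tau$ a small universal multiple of $\eps$, so that $C\tau\cT_0$ is absorbed in \eqref{eq:step2}.

On a bad cube, $1\le C_\eps(b_Q^2+\int_{2Q}V^{5/2})$. Hence, for any $\mu>0$, the other two terms in Lemma~\ref{lem:pauliLT} are at most
\[
C_\eps\Big(\int_{2Q}V^{5/2}+b_Q^2\Big)+Cb_Q^{3/2}\int_{2Q}V
\le C_\eps\int_{2Q}V^{5/2}+\Big(C_\eps+\frac\mu\alpha\Big)b_Q^2+\frac{C\alpha^3}{\mu^3}\Big(\int_{2Q}V\Big)^4 .
\]
By Lemma~\ref{lem:soft}(iii), the middle term is at most $\eps\cR_Q$ if $\mu=\mu_{\eps,\chi}$ and $\alpha$ are small. Finally, $\sum_Q\one_{O_Q}\cR_Q\le C(\cL+\cS)$. Inserting the resulting bound on $\mathcal B$ in \eqref{eq:step2} and \eqref{eq:step1} proves the proposition.
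\end{proof}

\subsection{The exclusion principle}\label{sec:pauli}

It remains to control the error $\la\cL\ra$.

\begin{proposition}\label{prop:pauli}
We have $\la\cL\ra\le C\big(\cP+\la\cS\ra+\int\lambda^{-5}\big)$, with $C$ independent of $\eps$.
\end{proposition}

\begin{proof}
Let $S\subset\{1,\dots,N\}$ be a random set that contains each index independently with probability $\varpi\in(0,\frac12)$. Write $\mathbb E$ for the average over $S$, and put $Y=(x_i)_{i\in S}$. For $j\notin S$ we have $r_j\le r'_Y\le r_Y$, so $\cW(r_j)$ refines $\cW(r_Y)$.

Let $D\in\cW(r_Y)$, and let $y_D$ be a point of $Y$ nearest to $z_D$ (any point of $\R^3$ if $Y$ is empty). If $\ell_D>\ell_0$, then $\lambda\ge100\ell_D$ on $D$, and all other points of $Y$ are at distance at least $99\ell_D$ from $D$. In every case, therefore,
\[
(r'_Y)^{-2}\le C\min\big(r_j^{-2},\ \ell_D^{-2}+|x-y_D|^{-2}\big)\quad\text{on }D .
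\]

We apply Lemma~\ref{lem:hardy} to $e^{-iA_D\cdot x}\psi$, where $\psi=\Psi(\cdot,\hat X_j)$. The operators $A_Q$ and $A_D$ commute, and $\Var_Q$ is invariant under constant unitaries. Hence
\[
\Var_Q(e^{-iA_D\cdot x}\psi)\le2\cP_Q[\psi]+C\int_{\frac32Q}|(A_Q-A_D)\psi|^2 .
\]
Let $P_D$ be the projection onto the functions $\one_D(x)e^{iA_D\cdot x}\phi$ with $\phi$ independent of $x$. We obtain
\begin{equation}\label{eq:D}
\int_D\frac{|\psi|^2}{(r'_Y)^2}\le C\sum_{\substack{Q\in\cW(r_j)\\Q\subset D}}\Big(\cP_Q[\psi]+\int_{\frac32Q}|(A_Q-A_D)\psi|^2\Big)+C\ell_D^{-2}\|P_D\psi\|^2 .
\end{equation}

Now sum over $D$, integrate over $\hat X_j$, sum over $j\notin S$, and apply $\mathbb E$. The left side becomes $(1-\varpi)\la\mathcal M\ra$, where
\[
\mathcal M(X)=\sum_j\mathbb E\;r'_{Y_j}(x_j)^{-2},\qquad Y_j=(x_i)_{i\in S\setminus\{j\}}.
\]
A given nearest neighbor of $x_j$ belongs to $Y_j$ with probability $\varpi$. Thus $\varpi\cL\le\mathcal M\le N$. The terms $\cP_Q[\psi]$ contribute at most $C\cP$. We estimate the other two terms in turn.

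\smallskip
\emph{The projections.} For fixed $Y$ and a fixed realization of $A$, the projection $P_D$ has rank $2$. It is the same for all $j\notin S$. Since $\Psi$ is antisymmetric in these electrons, $\sum_{j\notin S}(P_D)_j\le2$ on $\Psi$. The total contribution is therefore at most $C\,\mathbb E\la\sum_D\ell_D^{-2}\ra$.

If $x_i$ is a point of $Y$ nearest to $y$, then $d_2(y,Y)\ge\max(|y-x_i|,\frac12d_1(x_i,Y_i))$. Together with \eqref{eq:whitney}, this gives
\[
\sum_D\ell_D^{-2}\le C\int r_Y^{-5}\le C\int\lambda^{-5}+C\sum_{i\in S}r'_{Y_i}(x_i)^{-2}.
\]
The average of the last sum is $\varpi\mathcal M$.

\smallskip
\emph{The change of gauge.} Let $Q'$ run over the dyadic cubes with $Q\subset Q'\subsetneq D$. By Lemma~\ref{lem:soft}(ii) and the Cauchy--Schwarz inequality,
\[
|A_Q-A_D|^2\le C_\chi\alpha\sum_{Q'}\Big(\frac{\ell_{Q'}}{\ell_Q}\Big)^{1/2}\cR_{Q'}\le C_\chi\alpha\Big(\ell_Q^{-2}+\sum_{Q'}\ell_{Q'}^{5/2}\dG(\fs_{Q'})\Big).
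\]
The terms $\ell_Q^{-2}$ contribute at most $C_\chi\alpha\la\cL\ra$.

Fix $X$ and a dyadic cube $Q'$. For a given $j$, this cube occurs a bounded number of times, and only if $x_j\in2Q'$. When it occurs, $Q'\in\mathcal D(r_X)$ by \eqref{eq:whitney}. Moreover $\ell_D>\ell_0$ in that case, so $2Q'$ contains at most one point of $Y$. If $2Q'$ contains $n$ electrons, the average number of occurrences of $Q'$ is thus at most
\[
Cn\big((1-\varpi)^n+n\varpi(1-\varpi)^{n-1}\big)\le C/\varpi .
\]
Hence these terms contribute at most $C_\chi\alpha\varpi^{-1}\la\cS\ra$.

\smallskip
We have shown that
\[
(1-\varpi)\la\mathcal M\ra\le C\cP+C\varpi\la\mathcal M\ra+C\int\lambda^{-5}+C_\chi\alpha\varpi^{-1}\la\cL+\cS\ra .
\]
Fix a small universal $\varpi$, use $\mathcal M\ge\varpi\cL$, and take $\alpha$ small.
\end{proof}

\subsection{The Lieb--Thirring inequality and absence of binding}\label{sec:LT}

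\begin{proof}[Proof of Theorem~\ref{thm:LT}]
By Proposition~\ref{prop:pauli}, we can give $\eps$ a universal value for which
\[
c\big(\cP+\la\cS\ra\big)-C\eps\la\cL+\cS\ra\ge-\int\lambda^{-5}
\]
in Proposition~\ref{prop:master}. We then use \eqref{eq:lambda}, let $\lambda_0\to\infty$, and replace $V$ by $2V$. This proves \eqref{eq:LT} for bounded $V$ with compact support. The general case follows by monotone convergence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Theorem~\ref{thm:LT} with $V=0$ gives $E(N)\ge NE(1)$. The converse is the usual cluster argument \cite{LL}. One can approach $E(1)$ with states $\psi$ that are finite sums $\sum_iu_i\otimes F_i\Omega_{\mathrm f}$. Here $u_i\in C_c^\infty$, $\Omega_{\mathrm f}$ is the vacuum, and $F_i$ is a product of creation operators whose wave functions have compact support in $k$.

Translate $\sum_iu_i\otimes F_i$ by $y,2y,\dots,Ny$, apply the product of the translates to $\Omega_{\mathrm f}$, and antisymmetrize. For large $|y|$ the electrons have disjoint supports. All contractions between different translates tend to zero as $|y|\to\infty$, by the Riemann--Lebesgue lemma. The energy therefore tends to $N$ times that of $\psi$.
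\end{proof}

\subsection{Stability of matter}\label{sec:SM}

\begin{proof}[Proof of Theorem~\ref{thm:SM}]
The expectation of $V_{\mathrm C}$ is affine in each $Z_i$. We may therefore assume that all charges equal $Z$, at the price of deleting some nuclei. Let $\mathfrak D(x)=\min_i|x-R_i|$, and let $D_i$ be half the distance from $R_i$ to the nearest other nucleus. The electrostatic inequality of Baxter, in the form due to Lieb and Yau (see \cite{LY} and \cite[Chapter 5]{LS}), states that
\begin{equation}\label{eq:baxter}
V_{\mathrm C}\ge-(2Z+1)\sum_j\frac1{\mathfrak D(x_j)}+\frac{Z^2}8\sum_i\frac1{D_i}.
\end{equation}
Put $z=(2Z+1)\alpha$ and $V=(z/\mathfrak D-z^2)_+$. Then $z/\mathfrak D\le V+z^2$ and $\int V^{5/2}\le8\pi Mz^2$.

Let $M_q$ be the number of nuclei in $3q$. The cubes with $M_q=0$ contribute at most $\int_{\mathfrak D\ge1}\mathfrak D^{-4}\le4\pi M$ to $\sum_q(\int_q\mathfrak D^{-1})^4$. If $M_q\ge1$, splitting the integral at $\mathfrak D=M_q^{-1/3}$ gives $\int_q\mathfrak D^{-1}\le CM_q^{1/3}$.

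The balls $B(R_i,\min(D_i,1))$ with $R_i\in3q$ are disjoint and lie in $5q$. By H\"older's inequality, $M_q^{4/3}\le C\sum_{R_i\in3q}(1+D_i^{-1})$. Hence
\[
C_\chi\alpha^3\sum_q\Big(\int_qV\Big)^4\le C_\chi\alpha^3z^4\Big(M+\sum_i\frac1{D_i}\Big).
\]
Since $Z\le\alpha^{-2}$, we have $\alpha^3z^4\le9\alpha z^2$. For small $\alpha$, the right side is thus at most $z^2M+\frac18\alpha Z^2\sum_iD_i^{-1}$. Now \eqref{eq:SM} follows from \eqref{eq:baxter} and Theorem~\ref{thm:LT}.

For the volume bound we may assume that $|\Omega|<\infty$. Repeating the argument with $V+\mu\one_\Omega$ in place of $V$ gives
\[
\HH_N+\alpha V_{\mathrm C}-NE(1)\ge\mu\sum_j\one_\Omega(x_j)-Cz^2(N+M)-C_\chi(\mu^{5/2}+\alpha^3\mu^4)|\Omega| .
\]
Take $\mu=8Cz^2$, and note that $\alpha^3\mu^{3/2}$ is then bounded. The expectation in $\Psi$ yields $z^2N\le C_\chi z^5|\Omega|$, as claimed.
\end{proof}

\appendix

\section{Operators in Fock space}\label{app}

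We recall the standard facts used above; see for instance \cite{DG,GLL}. The symmetric Fock space over a Hilbert space $\mathfrak g$ is denoted by $\F(\mathfrak g)$. One has $\F(\mathfrak g\oplus\mathfrak g')\simeq\F(\mathfrak g)\otimes\F(\mathfrak g')$. Second quantization $\dG$ is linear and preserves inequalities between nonnegative forms. Moreover,
\begin{equation}\label{eq:A1}
\Phi(f)^2\le4a^*(f)a(f)+2\|f\|^2,\qquad a^*(f)a(f)=\dG(|f\ra\la f|)\le\|\omega^{-1/2}f\|^2\,\dG(\omega).
\end{equation}

If $\cI$ is an isometry, so is $\Gamma(\cI)=\bigoplus_n\cI^{\otimes n}$, and
\begin{equation}\label{eq:A2}
a(f)\Gamma(\cI)=\Gamma(\cI)a(\cI^*f),\qquad\Gamma(\cI)^*\dG(\omega)\Gamma(\cI)=\dG(\cI^*\omega\cI).
\end{equation}
One also has $\Phi(\cI f)\Gamma(\cI)=\Gamma(\cI)\Phi(f)$.

The fields $\Phi(f)$ with $f$ real in position space commute. In the Schr\"odinger representation they are Gaussian random variables. Since $x\mapsto g_x$ and $x\mapsto s_x$ are smooth in norm, the random fields $\Phi(g_x)$ and $\Phi(s_x)$ have smooth realizations. In particular, the diamagnetic inequality $|\nabla|\psi||\le|\Pi\psi|$ holds.

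Finally, by \eqref{eq:omega}, $\|\la k\ra^2\omega_\ell^{-1/2}g_0\|\le C_\chi\sqrt\alpha$ uniformly in $\ell\ge1$. For small $\alpha$, the Kato--Rellich theorem then shows that the operators $h(P)$ of Proposition~\ref{prop:one} are self-adjoint on the domain of $P_{\mathrm f}^2+\dG(\omega_\ell)$, and that they form an analytic family of type (A). Formula \eqref{eq:pull} is understood weakly, after integration against a test function of $k$. Since $\inf\omega_\ell>0$, every vector to which we apply $\tilde a(k)$ lies in the domain of $\cN^{1/2}$.

\end{document}
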